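\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\cH{\mathcal H}
\def\cN{\mathcal N}
\def\cG{\mathcal G}
\def\cC{\mathcal C}
\def\m{\mathfrak m}
\def\al{\alpha}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\diam{\operatorname{diam}}

\title{Exact Hausdorff Measure of Self-Similar Random Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Outside the critical dimension, a continuous self-similar random field with stationary increments has a deterministic exact Hausdorff gauge whenever it is ergodic under scaling and satisfies two integrability conditions. The Hausdorff measure recovers the time parameter from the range, or the local time from the level sets. No Gaussian or Markov structure is assumed. The gauge is computed for harmonizable and linear fractional stable fields.
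\end{abstract}

{\sc Running head}: Exact Hausdorff Measure of Random Fields

{\sc AMS Classification numbers}: 60G17, 60G18, 60G52, 60G60, 28A78.

\section{Introduction}

A gauge $\phi$ is exact for a random set if the Hausdorff measure $\cH^\phi$ of the set is almost surely positive and finite. For ranges and level sets of Brownian motion and stable L\'evy processes, exact gauges were found by Ciesielski and Taylor (1962), Taylor and Wendel (1966) and Taylor (1967). Talagrand (1995) treated the range of fractional Brownian motion from $\R^N$ to $\R^d$ with index $H$, and Xiao (1997) and Baraka and Mountford (2011) treated its level sets. The two gauges are
\begin{equation}\label{gauss}
r^{N/H}\log\log\tfrac1r\quad(N<Hd),\qquad
r^{N-Hd}\big(\log\log\tfrac1r\big)^{Hd/N}\quad(N>Hd).
\end{equation}
See Luan and Xiao (2012) and Lee (2022) for other Gaussian fields. These proofs depend on independent increments or on Gaussian conditioning and small ball estimates.

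Fields with heavy tails and dependent increments offer neither tool. In his paper on their moduli of continuity, Xiao (2010, Example 4.1) observed that the known bounds for the harmonizable fractional stable field resemble those for fractional Brownian motion. He raised the question of their sharpness and asked for methods that reach the fine structure of this and other stable fields. There has been progress on moduli of continuity [Panigrahi, Roy and Xiao (2021), Ayache and Xiao (2023)], on dimensions [Shieh and Xiao (2010)], and on the local time theory begun by Nolan (1989) [Xiao (2011), Ayache and Xiao (2016)]. These works do not give exact gauges. For general self-similar fields, dimension results go back to Z\"ahle (1991).

We show that the existence of an exact gauge is a consequence of ergodicity. In Section 2 we consider an arbitrary continuous self-similar field $X$ with stationary increments which is ergodic under scaling. Under two integrability conditions we construct a deterministic $\phi$ such that, almost surely, for all Borel sets $A$,
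\[
\cH^\phi(X(A))=\la(A)\quad(N<Hd),\qquad
\cH^\phi(X^{-1}(0)\cap A)=L(0,A)\quad(N>Hd).
\]
Here $\la$ is Lebesgue measure and $L$ is the local time. In Section 3 we give a formula for $\phi$ when correlations between scales decay at least logarithmically. Section 4 concerns stable fields. The level set theorem holds for every nonzero continuous symmetric $\al$-stable process that is self-similar of index $H<1$ and has stationary ergodic increments, provided $\al>1$. Continuous linear fractional stable motion has the Gaussian gauges \eqref{gauss}. The harmonizable field does not: for all $0<\al<2$ its gauges are
\begin{equation}\label{harm}
r^{N/H}\big(\log\log\tfrac1r\big)^{1+\frac NH(\frac1\al-\frac12)},\qquad
r^{N-Hd}\big(\log\log\tfrac1r\big)^{\frac{Hd}N+d(\frac1\al-\frac12)}.
\end{equation}
We do not treat the critical case $N=Hd$.

The closest predecessor of the construction in Section 2 is the exact gauge for SLE of OpenAI (2026); see also Zhan (2026). That proof uses moments of all orders, finite batches of scales with one residual scale each, and a gauge defined as an infimum. Ours has the same architecture. There the Markov property guarantees a success in each batch. Here we choose the scales at random, so that the ergodic theorem suffices, and we keep the gauge regularly varying, so that the measure can be identified.

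We write $K$ for a positive finite constant whose value may change, $B(x,r)$ for a closed ball, $B$ for the unit ball of $\R^N$, and $c_d$ for the volume of the unit ball of $\R^d$. A gauge is a continuous function, defined and increasing near $0$, with $\phi(0+)=0$.

\section{A general result on exact Hausdorff measure}

Let $\cC$ be the space of continuous maps $\R^N\to\R^d$. For $y\in\R$ and $h\in\R^N$ put
\[
S_yf(t)=2^{yH}f(2^{-y}t),\qquad \theta_hf(t)=f(t+h)-f(h),
\]
so that $S_y\theta_h=\theta_{2^yh}S_y$. A random element $X$ of $\cC$ is \emph{$H$-sssi} if all $S_y$ and $\theta_h$ preserve its law. Its components need not be independent. We always assume that $0<H<1$ and $N\ne Hd$, and we set $\beta=\min\{d,N/H\}$. The case $N<Hd$ is called \emph{transient} and the case $N>Hd$ \emph{recurrent}.

For real $k>0$ define the sojourn times
\[
T_k(f)=\begin{cases}
\la\{s:|s|\le k,\ |f(s)|\le1\}&\text{(transient case)},\\
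k^d\,\la\{s:|s|\le 1,\ |f(s)|\le1/k\}&\text{(recurrent case)}.
\end{cases}
\]
Let $\cN(f)$ be the least number of unit balls that cover $f([0,1]^N)$. We write $T_k$ and $\cN$ when $f=X$. The local time $L(x,\cdot)$ is the vague limit, as $\delta\to0$, of the measures $(c_d\delta^d)^{-1}1\{|X(t)-x|\le\delta\}\,dt$, whenever this limit exists.

We use the following conditions.
\begin{itemize}
\item[(i)] The law of $X$ is ergodic under $\{S_y\}$.
\item[(ii)] $\sup_{k\ge1}\E T_k^p<\infty$ for every $p\ge1$.
\item[(iii)] There is a $\sigma$-field $\cG$ such that, conditionally on $\cG$, the field $X$ has stationary increments, and $\E(\cN\mid\cG)<\infty$ a.s.
\end{itemize}
In particular (iii) holds if $\E\cN<\infty$. The conditional form allows for heavy tails.

\begin{theorem}\label{main}
Let $X$ be $H$-sssi and satisfy {\rm(i)--(iii)}. There is a deterministic gauge $\phi$, regularly varying at $0$, with the following property.
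\begin{itemize}
\item[(a)] If $N<Hd$, then $\phi$ has index $N/H$ and, almost surely,
\begin{equation}\label{range}
\cH^\phi(X(A))=\la(A)\quad\text{for all Borel }A\subset\R^N.
\end{equation}
\item[(b)] If $N>Hd$, then $\phi$ has index $N-Hd$. Almost surely, for $x=0$ and for almost every $x\in\R^d$, the local time exists and
\begin{equation}\label{level}
\cH^\phi(X^{-1}(x)\cap A)=L(x,A)\quad\text{for all Borel }A\subset\R^N.
\end{equation}
Also $0<L(0,B)<\infty$ a.s. If $d=1$, then \eqref{level} holds a.s.\ for every fixed $x$.
\end{itemize}
\end{theorem}

We first give simple criteria for (i) and (iii).

\begin{lemma}\label{easy}
Let $X$ be $H$-sssi. If $X$ is ergodic under $\{\theta_h\}$, then {\rm(i)} holds. If $\E\sup_{[0,1]^N}|X|^q<\infty$ for some $q>\beta$, then $\E\cN^s<\infty$ for $1<s<q/\beta$.
\end{lemma}

\begin{proof}
The first assertion is Mautner's argument. If a bounded functional $F$ is invariant under $\{S_y\}$, then
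\[
\|F\circ\theta_h-F\|_2=\|F\circ S_y\circ\theta_h-F\circ S_y\|_2=\|F\circ\theta_{2^yh}-F\|_2,
\]
which tends to $0$ as $y\to-\infty$.

Next let $w=\diam X([0,1]^N)$. The bound $\cN\le K(1+w)^d$ settles the case $\beta=d$. If $\beta=N/H$, subdivide each dyadic cube $Q\subset[0,1]^N$ as long as $\diam X(Q)>1$. This gives $\cN\le1+2^N\sum_Q1\{\diam X(Q)>1\}$. Hence
$\|\cN\|_s\le1+2^N\sum_{i\ge0}2^{iN}\P(w>2^{iH})^{1/s}<\infty$.
\end{proof}

The second assertion of the next lemma is a form of the Palm property of occupation measures; compare Z\"ahle (1991).

\begin{lemma}\label{loc}
Assume {\rm(ii)}. In the recurrent case:
\begin{itemize}
\item[(a)] Almost surely, $L(x,\cdot)$ exists for almost every $x$, is carried by $X^{-1}(x)$, and satisfies $\int L(x,A)\,dx=\la(A)$ for all Borel $A$.
\item[(b)] Let $\mathcal P\subset\cC$ be Borel and invariant under the maps $f\mapsto f(h+\cdot)$. If a.s.\ $X-x\in\mathcal P$ for almost every $x$, then $X\in\mathcal P$ a.s.
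\end{itemize}
In both cases $T=T(X)=\lim_{k\to\infty}T_k$ exists a.s., is positive, and has all moments. In the recurrent case $T=c_dL(0,B)$.
\end{lemma}

\begin{proof}
The transient case follows from monotone convergence and continuity. In the recurrent case, let $\mu_U$ be the image of $\la|_U$ under $X$, where $U$ is a ball. By (ii), Fatou's lemma, scaling and stationarity of increments,
$\liminf_{\delta\to0}\delta^{-d}\mu_U(B(X(t),\delta))<\infty$ a.s.\ for each $t$. By Fubini's theorem the lower derivative of $\mu_U$ is a.s.\ finite $\mu_U$-almost everywhere. Hence $\mu_U$ is absolutely continuous [Mattila (1995, Theorem 2.12)]. Lebesgue's differentiation theorem, applied to the images of $g(t)\,dt$ for a countable dense family of $g\in C_c(\R^N)$, now gives (a).

Under the hypothesis of (b), absolute continuity shows that a.s.\ $\theta_tX\in\mathcal P$ for almost every $t$. Since $\theta_tX$ has the law of $X$, (b) follows.

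In particular $L(0,\cdot)$ exists a.s. It charges only countably many spheres centered at $0$, so by scaling it a.s.\ does not charge $\partial B$. Thus $T_k\to c_dL(0,B)$. The density of $\mu_U$ is positive $\mu_U$-almost everywhere. Taking small rational balls $U$, we get $L(X(t),B(t,1))>0$ for almost every $t$, and hence $T>0$ a.s. The moments are finite by Fatou's lemma.
\end{proof}

Call $\psi:[0,\infty)\to(0,\infty)$ \emph{admissible} if $\inf\psi>0$ and the Lipschitz constant of $\log\psi$ on $[y,\infty)$ tends to $0$ as $y\to\infty$. Such a function defines a regularly varying gauge
\[
\phi_\psi(r)=\begin{cases}
r^{N/H}\,\psi\big(H^{-1}\log_2(1/r)\big)&\text{(transient case)},\\
r^{N-Hd}\,\psi\big(\log_2(1/r)\big)&\text{(recurrent case)}.
\end{cases}
\]

\begin{proposition}\label{crit}
Assume {\rm(i)--(iii)}, and let $\zeta$ be $\cG$-measurable with $0<\zeta\le1$. Let $\psi$ be admissible, and suppose that for some constant $K_1$
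\begin{equation}\label{sum}
\sum_{i\ge1}\P(T>K_1\psi(i))<\infty.
\end{equation}
Suppose also that there is $c>0$ with the following property. For every $\ep>0$ there are real numbers $k,u,n\ge1$ and a nonempty finite set $J\subset[0,\infty)$ such that
\begin{gather}
k2^{-j}\le\ep\quad\text{and}\quad 2Nku\le2^{H(n-j)}\qquad(j\in J),\label{size}\\
\psi(n)\Big\{u\,\P\big(T_k(S_jX)\le c\psi(j)\text{ for all }j\in J\big)+\E(\zeta\cN;\,\cN>u)\Big\}\le\ep.\label{bad}
\end{gather}
Then the conclusions of Theorem \ref{main} hold for $D\phi_\psi$, where $D\in(0,\infty)$ is a constant.
\end{proposition}

\begin{proof}
Write $\phi=\phi_\psi$.

\emph{Step 1: covering.} Put $\nu(A)=\cH^\phi(X(A))$ in the transient case, and $\nu(A)=\int^*\cH^\phi(X^{-1}(x)\cap A)\,dx$ in the recurrent case. We claim that a.s.
\begin{equation}\label{cover}
\nu(A)\le K\la(A)\quad\text{for all Borel }A.
\end{equation}
As in Talagrand (1995), we use economical sets at several scales and cover the remainder at one scale.

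Give a box $B(t,r)\times B(x,\rho)\subset\R^N\times\R^d$ the \emph{cost} $\phi(2\rho)$ in the transient case and $\phi(2r)\rho^d$ in the recurrent case. Suppose that the graph of $X$ over a compact set $F$ has a sequence of covers by boxes whose radii tend to $0$. Then $\nu(F)$ is at most $K$ times the lower limit of their total costs. In the recurrent case this is Fatou's lemma.

Fix $\ep$ and the corresponding $k,u,n,J$. For $Q=2^{-n}(h+[0,1]^N)$ with $h\in\mathbb Z^N$, put $t_Q=2^{-n}h$ and $f_Q=\theta_hS_nX=S_n\theta_{t_Q}X$. Call $Q$ \emph{good} if $\cN(f_Q)\le u$ and $T_k(S_{j-n}f_Q)>c\psi(j)$ for some $j\in J$. To a good cube attach, for one such $j$, the box
\[
B(t_Q,k2^{-j})\times B(X(t_Q),2^{-jH})\quad\text{or}\quad
B(t_Q,2^{-j})\times B(X(t_Q),k^{-1}2^{-jH})
\]
in the transient or recurrent case respectively. Since $X(Q)$ is connected, its diameter is at most $2u2^{-nH}$. By \eqref{size}, the box contains the graph over $Q$.

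The graph spends time at least $c2^{-jN}\psi(j)$ in this box in the transient case, and at least $ck^{-d}2^{-jN}\psi(j)$ in the recurrent case. Hence the box with tripled radii costs at most $K$ times the time spent in the original box, with $K$ independent of $\ep$.

Let $F\subset U$ with $U$ open. Go through the boxes of the good cubes that meet $F$ in order of increasing $j$, keeping each one that is disjoint from those already kept. The triples of the kept boxes cover all these boxes. For small $\ep$ the kept boxes lie over $U$, so the triples have total cost at most $K\la(U)$.

The graph over a bad cube is covered by $\cN(f_Q)$ boxes with radii $\sqrt N2^{-n}$ and $2^{-nH}$. Each costs at most $K2^{-nN}\psi(n)$. The bad cubes with $|t_Q|\le R$ therefore cost at most $KW_\ep(S_nX)$, where
\[
W_\ep(f)=\psi(n)2^{-nN}\sum_{|h|\le R2^n}\Xi(\theta_hf)
\]
and
\[
\Xi(f)=\cN(f)\,1\big\{\cN(f)>u,\text{ or }T_k(S_{j-n}f)\le c\psi(j)\text{ for all }j\in J\big\}.
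\]
Conditional stationarity gives $\E\zeta\Xi(\theta_hX)=\E\zeta\Xi(X)$. By self-similarity and \eqref{bad}, $\E\zeta W_\ep(X)\le KR^N\ep$ for $R\ge1$. Thus $W_\ep(X)\to0$ in probability. So does $W_\ep(S_nX)$, which has the same law. Along a sequence $\ep\to0$ the convergence is almost sure for all integers $R$. On this event $\nu(F)\le K\la(U)$ for all $F\subset U$. Exhausting $U$ by compact sets and using outer regularity of $\la$ proves \eqref{cover}.

\emph{Step 2: densities.} For a Radon measure $\mu$ let
\[
\overline D\mu(x)=\lim_{r\to0}\sup\Big\{\frac{\mu(C)}{\phi(\diam C)}:\ C\ni x\text{ compact},\ 0<\diam C<r\Big\}.
\]
It suffices to use finite unions of rational cubes, so this quantity is measurable in $(\mu,x)$. The density theorem for doubling gauges [Federer (1969, 2.10.17--18)] states that, for Borel $E$ and $0<a<\infty$,
\begin{equation}\label{dens}
\begin{split}
\overline D\mu\le a\text{ on }E\ &\Longrightarrow\ \mu(E)\le a\cH^\phi(E),\\
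\overline D\mu\ge a\text{ on }E\ &\Longrightarrow\ \mu(E)\ge a\cH^\phi(E).
\end{split}
\end{equation}

\emph{Step 3: the transient case.} Let $\mu_U$ be the image of $\la|_U$ under $X$, and put $D_R(X)=\overline D\mu_{B(0,R)}(0)$. We have $\mu_{B(0,R)}(B(0,2^{-iH}))\le2^{-iN}T(S_iX)$. So \eqref{sum} and the Borel--Cantelli lemma give $D_R<\infty$ a.s.

Regular variation gives $D_R(S_yX)=D_{2^{-y}R}(X)$. Thus $D_R$ is monotone in $R$ while its law does not depend on $R$. All the $D_R$ therefore coincide a.s., and by (i) they equal a constant $D$.

By Fubini's theorem, a.s.\ there is a null set $Z\subset\R^N$ outside which $D_R(\theta_tX)=D$ for all $R$. Let $U$ be nonempty, bounded and open, and let $G\subset U\setminus Z$ be $\sigma$-compact and of full measure in $U$. Then $\overline D\mu_U=D$ on $X(G)$, and $\mu_U(X(G))=\la(U)$. By \eqref{cover}, $\cH^\phi(X(G))<\infty$ and $\cH^\phi(X(U\setminus G))=0$. Now \eqref{dens} forces $D>0$ and gives $D\cH^\phi(X(U))=\la(U)$.

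For Borel $A\subset U$, outer regularity gives $D\cH^\phi(X(A))\le\la(A)$. The same bound holds for $U\setminus A$, so both are equalities. This proves \eqref{range} for $D\phi$.

\emph{Step 4: the recurrent case.} We have $c_dL(0,B(0,2^{-i}))=2^{-i(N-Hd)}T(S_iX)$. So the upper density of $L(0,\cdot)$ at $0$ is a.s.\ finite by \eqref{sum}. It is invariant under scaling, and hence equals a constant $D$.

By Fubini's theorem, a.s.\ there is a Borel null set $Z$ outside which $L(X(t),\cdot)$ has upper density $D$ at $t$. By Lemma \ref{loc}(a) and \eqref{cover}, for almost every $x$ both $L(x,\cdot)$ and $\cH^\phi(X^{-1}(x)\cap\cdot)$ are locally finite and vanish on $Z$. If $D=0$, then \eqref{dens} would give $L(x,\cdot)=0$ for almost every $x$, which is impossible. Hence $D>0$, and \eqref{dens} gives \eqref{level} for $D\phi$ and almost every $x$.

The validity of \eqref{level} at $x=0$ is a Borel property of the path. Indeed, it can be tested on closed rational boxes $A$. For these, $\cH^\phi(f^{-1}(0)\cap A)$ is a monotone limit of upper semicontinuous functions of $f$, as one sees by using open covers. Lemma \ref{loc}(b) now gives \eqref{level} at $x=0$. By scaling, the probability of \eqref{level} is unchanged when $x$ is multiplied by a positive number. This gives the assertion for $d=1$.
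\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\zeta=(1+\E(\cN\mid\cG))^{-1}$, so that $\E\zeta\cN\le1$. For each integer $l\ge1$, choose first $u_l\ge1$ and then $p=p_l\ge l$ such that
\begin{equation}\label{choice}
l^3\Big\{2u_l\exp(-\tfrac12e^{p/2})+\E(\zeta\cN;\,\cN>u_l)\Big\}\le1/l.
\end{equation}
The function $x^p\P(T>x)$ is bounded on $(0,\infty)$. Choose $x_l$ at which it is at least half its supremum, and put $\pi_l=\P(T>x_l)$. Then
\begin{equation}\label{tail}
\P(T>ax_l)\le2a^{-p}\pi_l\qquad(a>0).
\end{equation}
If $x_0>0$ satisfies $\P(T>x_0)\ge1/2$, then $x_l\ge x_0/4$. Choose $k=k_l\ge1$ with $\P(T_k>x_l)\ge\pi_l/2$, and put $m=\lceil e^{p/2}/\pi_l\rceil$.

Let $y_0=\log_2(lk)$. Sample $m$ points independently and uniformly from $[y_0,y_0+Y]$, independently of $X$. The probability that $T_k(S_jX)\le x_l$ at all sampled points $j$ is
\[
\E\Big(1-\frac1Y\int_{y_0}^{y_0+Y}1\{T_k(S_yX)>x_l\}\,dy\Big)^m.
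\]
By (i) and the ergodic theorem, this tends as $Y\to\infty$ to $(1-\P(T_k>x_l))^m\le\exp(-e^{p/2}/2)$. Hence there is a deterministic set $J_l\subset[y_0,\infty)$ of at most $m$ points with
\begin{equation}\label{batch}
\P\big(T_k(S_jX)\le x_l\text{ for all }j\in J_l\big)\le2\exp(-\tfrac12e^{p/2}).
\end{equation}
Finally, choose $n_l$ so large that \eqref{size} holds with $\ep=1/l$.

Let $\psi$ be the infimum of all the functions
\[
g_{l,j}(y)=x_le^{|y-j|/l}\quad(j\in J_l),\qquad g_l(y)=l^3e^{|y-n_l|/l},\qquad l\ge1.
\]
It is bounded away from $0$. For each $l$, the finitely many functions with first index less than $l$ exceed $g_l$ on some half-line. On that half-line $\log\psi$ is $1/l$-Lipschitz. So $\psi$ is admissible.

By \eqref{tail} and Markov's inequality,
\[
\sum_{j\in J_l}\sum_i\P(T>e\,g_{l,j}(i))\le Km\pi_le^{-p}\le Ke^{-l/2},\qquad
\sum_i\P(T>e\,g_l(i))\le Kl^{-2}.
\]
Summing over $l$ gives \eqref{sum} with $K_1=e$. Moreover $\psi\le x_l$ on $J_l$ and $\psi(n_l)\le l^3$. So \eqref{choice} and \eqref{batch} give \eqref{bad} with $c=1$ and $\ep=1/l$. Proposition \ref{crit} completes the proof.
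\end{proof}

\section{Sojourn moment index}

The gauge just constructed is adapted to a possibly very sparse set of scales. Under a weak mixing condition all scales can be used, and the gauge can be read from the moments of $T$.

\begin{definition}
For $p\ge1$ let $M(p)=(\E T^p)^{1/p}$. The sojourn moment index of $X$ is
$\tau=\limsup_{p\to\infty}\log M(p)/\log p$.
\end{definition}

On measurable maps $B\to\R^d$ we use the distance $\varrho(f,g)=\int_B1\wedge|f-g|\,d\la$. For a constant $\eta\in(0,1)$, consider the following quantitative conditions.
\begin{itemize}
\item[(i$'$)] $|\mathrm{Cov}(F(X),G(S_yX))|\le Ky^{-\eta}$ for all $y\ge1$ and all $[0,1]$-valued functionals $F,G$ that are $1$-Lipschitz for $\varrho$.
\item[(ii$'$)] Condition (ii) holds, $\tau<\infty$, and $\E|T_k-T|\le Kk^{-\eta}$ for $k\ge1$.
\item[(iii$'$)] Condition (iii) holds with $\cN^{1+\eta}$ in place of $\cN$.
\end{itemize}

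\begin{theorem}\label{explicit}
Let $X$ be $H$-sssi and satisfy {\rm(i$'$)--(iii$'$)}. Then the conclusions of Theorem \ref{main} hold for a constant multiple $\phi$ of
\[
r^{N/H}M\big(\log\log\tfrac1r\big)\quad(N<Hd),\qquad
r^{N-Hd}M\big(\log\log\tfrac1r\big)\quad(N>Hd).
\]
If $M(p)\asymp p^\tau$, one may replace $M(p)$ by $p^\tau$. In the recurrent case, the upper limit of $L(0,B(0,r))/\phi(r)$ as $r\to0$ is a.s.\ a positive finite constant.
\end{theorem}

The proof uses an elementary fact about moments.

\begin{lemma}\label{mom}
Suppose that $\tau<\infty$. The Lipschitz constant of $\log M$ on $[p,\infty)$ tends to $0$ as $p\to\infty$. For every $\ep>0$ there is $c_0>0$ such that
\begin{equation}\label{often}
\P(T>2c_0M(p))\ge e^{-\ep p}\quad\text{for arbitrarily large }p.
\end{equation}
\end{lemma}

\begin{proof}
The function $p\log M(p)$ is convex and $O(p\log p)$. Its derivative is therefore $O(\log p)$, and that of $\log M$ is $O(p^{-1}\log p)$.

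Choose $b>2$ and $c_0>0$ with $2c_0+e^{-\ep b/2}\le b^{-\tau-1}$. If \eqref{often} fails, then the Cauchy--Schwarz inequality gives, for all large $p$,
\[
M(p)\le2c_0M(bp)+M(2p)\,\P\big(T>2c_0M(bp)\big)^{1/(2p)}\le b^{-\tau-1}M(bp).
\]
Iterating contradicts the definition of $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
The variables $F(S_yX)$, with $F$ Lipschitz and $y\in\R$, span a dense subspace of $L^2(\sigma(X))$. So (i$'$) implies that scaling is mixing, and (i) holds.

Let $\psi(y)=M(\log(y\vee e))$, which is admissible by Lemma \ref{mom}. Markov's inequality gives $\P(T>e^2\psi(i))\le i^{-2}$, so \eqref{sum} holds.

Put $\sigma_\delta(f)=\la\{s\in B:|f(s)|\le\delta\}$. Then
\begin{equation}\label{sigma}
T_k(f)=\delta^{-\beta}\sigma_\delta(S_{-z}f),
\end{equation}
where $(\delta,z)=(k^{-H},\log_2k)$ in the transient case and $(\delta,z)=(1/k,0)$ in the recurrent case.

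Fix a small $\ep>0$, take a large $p$ as in \eqref{often}, and put $k=e^{2\ep p/\eta}$. By \eqref{sigma}, $(\delta/2)^{-\beta}\sigma_{\delta/2}(X)$ has the law of $T_{k'}$ for some $k'\ge k$. Writing $v=(\delta/2)^\beta c_0M(p)$, we obtain from (ii$'$) that
\[
\P(\sigma_{\delta/2}(X)\ge v)\ge e^{-\ep p}-Ke^{-2\ep p}\ge\tfrac12e^{-\ep p}.
\]
Let $\chi:\R^d\to[0,1]$ be $2/\delta$-Lipschitz, equal to $1$ on $B(0,\delta/2)$ and to $0$ outside $B(0,\delta)$. Define
\[
F(f)=1\wedge\Big(\frac2v\int_B\chi(f(s))\,ds-1\Big)_+.
\]
Its Lipschitz constant for $\varrho$ is at most $Kk^{d+1}$, and $\E F(X)\ge e^{-\ep p}/2$. Furthermore, $F(S_{j-z}X)>0$ implies $T_k(S_jX)>cM(p)$, where $c=2^{-\beta-1}c_0$.

Take $m=\lfloor e^p/3\rfloor$, $J=\{m+1,\dots,2m\}$ and $n=3m$. Then $\psi\le M(p)$ on $[0,n]$. Apply Chebyshev's inequality and (i$'$) to $m^{-1}\sum_{j\in J}F(S_{j-z}X)$. The probability in \eqref{bad} is then at most
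\[
Ke^{2\ep p}k^{2d+2}m^{-\eta}\le Ke^{-\eta p/2},
\]
provided $\ep$ was chosen small enough in terms of $d$ and $\eta$.

Let $u=e^{\eta p/4}$ and $\zeta=(1+\E(\cN^{1+\eta}\mid\cG))^{-1}$. The left side of \eqref{bad} is at most $KM(p)(e^{-\eta p/4}+u^{-\eta})$, which tends to $0$ as $p\to\infty$. Also $k2^{-m}\to0$ and $2Nku\le2^{Hm}$ for large $p$. Hence Proposition \ref{crit} applies.

By Lemma \ref{mom}, $\phi_\psi$ is asymptotic to the stated gauge. The hypotheses of Proposition \ref{crit} also hold for any admissible function comparable to $\psi$, which gives the second assertion. Finally, the upper limit in the last assertion is comparable to the density in Step 4 of that proposition, and it is invariant under scaling.
\end{proof}

\section{Applications to stable random fields}

In this section the components of $X$ are independent copies of a nonzero, continuous, real-valued, symmetric $\al$-stable $H$-sssi field $X_0$, with $0<\al<2$. There is a real measurable kernel $f_t\in L^\al(E,\m)$ such that
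\[
\E\exp\Big(i\sum_{j=1}^nu_jX_0(t_j)\Big)=e^{-\|u\|^\al},\qquad
\|u\|=\Big\|\sum_{j=1}^nu_jf_{t_j}\Big\|_\al.
\]
See Samorodnitsky and Taqqu (1994) for this, and for the fact that $\sup_{[0,1]^N}|X_0|$ has moments of all orders less than $\al$. Put $\kappa_\al=1/\al-1/2$.

\subsection{Moment and mixing estimates}

For distinct nonzero points $t_1,\dots,t_n$, set $t_0=0$ and $\ell_j=\min_{0\le i<j}|t_j-t_i|$. Given $\kappa\ge0$, we say that $X_0$ has property $(V_\kappa)$ if for every $\ep\in(0,H)$ there is $K$ such that, for all $n$, all such points and all $a>0$,
\begin{equation}\label{V}
\int_{\R^n}e^{-\|u\|^\al}du\le(Kn^\kappa)^n\prod_{j=1}^n\omega(\ell_j),\qquad
\omega(\ell)=\ell^{-H}\max\Big\{\frac\ell a,\frac a\ell\Big\}^\ep.
\end{equation}
This is a form of local nondeterminism that keeps track of the dependence on $n$. Note that $\omega$ is decreasing and $\omega(\ell)\ge\ell^{-H}$. Under \eqref{V}, the vector $(X_0(t_j))_{j\le n}$ has a continuous density $p_t$. Its maximum is $p_t(0)=(2\pi)^{-n}\int e^{-\|u\|^\al}du$.

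\begin{lemma}\label{upper}
Property $(V_\kappa)$ implies {\rm(ii$'$)} and $M(p)\le Kp^{\beta(H/N+\kappa)}$. It also implies $\E T_k^n\le\E T^n$ for all $k>0$ and all integers $n\ge1$.
\end{lemma}

\begin{proof}
\emph{Transient case.} Take $a=n^{\kappa/H}$ and $(H-\ep)d>N$. Deleting points can only increase the remaining $\ell_j$. Applying \eqref{V} to the best subset of the points gives
\[
\P\Big(\max_j|X(t_j)|\le1\Big)\le\prod_j\min\{1,Kn^\kappa\omega(\ell_j)\}^d
\le K^n\prod_j\min\{1,a/\ell_j\}^{(H-\ep)d}.
\]
Integrate over $t_n,\dots,t_1\in\R^N$ in this order. Each step contributes at most $Kna^N$, so $M(n)\le Kn^{1+\kappa N/H}$. Also $T_k\le T$ and $\E(T-T_k)\le K\int_{|s|>k}|s|^{-(H-\ep)d}ds$, which gives (ii$'$).

\emph{Recurrent case.} Take $a=n^{-1/N}$ and $(H+\ep)d<N$. Then
\[
\int_B\omega(\ell_j)^d\,dt_j\le Ka^{-Hd}+n\int_{|s|\le a}\omega(|s|)^d\,ds\le Kn^{Hd/N}.
\]
Hence
\[
\E T_k^n\le c_d^n\int_{B^n}p_t(0)^d\,dt\le\big(Kn^{d(H/N+\kappa)}\big)^n.
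\]
By dominated convergence the first inequality becomes an equality as $k\to\infty$. By uniform integrability the middle term equals $\E T^n$.

For the rate, take $n=2$ and $t\in B^2$. If $\|u\|=1$, then $\|\cdot\|\le K$ on the rectangle $\{su+v:|s|\le1,\ v\perp u,\ |v|\le1\}$, whose area is $4|u|$. So $|u|\le Kp_t(0)\|u\|$ for all $u$. By homogeneity,
\[
|\nabla p_t|\le Kp_t(0)\int\|u\|e^{-\|u\|^\al}du\le Kp_t(0)^2.
\]
The density $P_t$ of $(X(t_1),X(t_2))$ therefore satisfies
$0\le P_t(0)-P_t(x)\le Kp_t(0)^{d+\gamma}|x|^\gamma$ for $0<\gamma\le1$. For small $\gamma$ this bound is integrable over $B^2$. It follows that $\E T_kT_{k'}=\E T^2+O(k^{-\gamma})$ for $k'\ge k$, and so $\E(T_k-T)^2\le Kk^{-\gamma}$.
\end{proof}

\begin{lemma}\label{lower}
Assume $(V_{\kappa'})$ for some $\kappa'$. Let $\kappa\ge0$, and suppose that
\begin{equation}\label{square}
\Big\|\Big(\sum_{j=1}^m(f_{t_j}-f_{s_j})^2\Big)^{1/2}\Big\|_\al\le Km^{1/\al-\kappa}\max_j|t_j-s_j|^H
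\end{equation}
for all $m$ and all points $s_j,t_j$. Then $M(p)\ge K^{-1}p^{\beta(H/N+\kappa)}$. Condition \eqref{square} always holds with $\kappa=0$.
\end{lemma}

\begin{proof}
The last assertion follows from $(\sum a_j^2)^{\al/2}\le\sum|a_j|^\al$.

Put $\gamma=H/N+\kappa$. Order $n$ distinct nonzero points of $B$ by choosing at each step a point farthest from $\{t_0,\dots,t_{j-1}\}$. Then $t_0,\dots,t_j$ are $\ell_j$-separated, so $\ell_j\le Kj^{-1/N}$. Let $j'<j$ satisfy $|t_j-t_{j'}|=\ell_j$. For $1\le2^i\le n$ define
\[
I_i=\{j\le n:2^i\le j<2^{i+1}\},\qquad
O_i=\Big(\sum_{j\in I_i}(f_{t_j}-f_{t_{j'}})^2\Big)^{1/2},
\]
and let $w^\al=\sum_i2^iO_i^\al/\|O_i\|_\al^\al$. Consider the quadratic form
\[
q(u)=\int_{w>0}\Big(\sum_ju_jf_{t_j}\Big)^2w^{\al-2}\,d\m.
\]
All $f_{t_j}$ vanish where $w=0$, and $|x|^\al\le w^\al+x^2w^{\al-2}$. So $\|u\|^\al\le2n+q(u)$.

Let $e_j$ be the standard basis vectors, with $e_0=0$. The vectors $\Delta_j=e_j-e_{j'}$ have determinant $1$. By \eqref{square},
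\[
\sum_{j\in I_i}q(\Delta_j)\le2^{i(1-2/\al)}\|O_i\|_\al^2\le K2^{i-2i\gamma}.
\]
Let $\delta=n^{-\gamma}$, and let $\xi$ be a standard Gaussian vector in $\R^n$. Hadamard's inequality in the basis $(\Delta_j)$ gives
\begin{align*}
\E\exp\Big(-\sum_j\frac{X_0(t_j)^2}{2\delta^2}\Big)=\E e^{-\|\xi/\delta\|^\al}
&\ge e^{-2n}\det(I+2\delta^{-2}q)^{-1/2}\\
&\ge K^{-n}\prod_j\big(1+\delta^{-2}q(\Delta_j)\big)^{-1/2}.
\end{align*}
By concavity,
$\sum_j\log(1+\delta^{-2}q(\Delta_j))\le\sum_i2^i\log(1+K(n2^{-i})^{2\gamma})\le Kn$.
The expectation is therefore at least $K^{-n}$.

Raise this bound to the power $d$ and integrate over $B^n$. It shows that
\[
\int_Be^{-|X(s)|^2/(2\delta^2)}ds=\int_0^\infty\sigma_{\delta y}(X)\,ye^{-y^2/2}\,dy
\]
has $L^n(\P)$ norm at least $K^{-1}$. By \eqref{sigma}, Lemma \ref{upper} and Minkowski's inequality, this norm is at most $K\delta^\beta M(n)$.
\end{proof}

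The next lemma is the volume argument of Ball (1991), in a form that covers all $\al<2$.

\begin{lemma}\label{BL}
Let $\|u\|^\al=\int|\langle u,v\rangle|^\al d\mu$ for an $\R^n$-valued function $v$ and a measure $\mu$. Suppose that $\Gamma=\int v\otimes v\,d\mu$ is finite and invertible, and that $\langle u,v\rangle^2\le\Lambda\langle\Gamma u,u\rangle$ pointwise for all $u$. Then
\[
\int e^{-\|u\|^\al}du\le(K\Lambda^{\kappa_\al})^n(\det\Gamma)^{-1/2},
\]
where $K$ depends only on $\al$.
\end{lemma}

\begin{proof}
By a linear change of variables, assume $\Gamma=I$, so that $|v|^2\le\Lambda$. Let $\nu$ be the image of $|v|^2\mu$ under $v/|v|$. Then $\int e\otimes e\,\nu(de)=I$, and
\[
\|u\|^\al\ge b\int|\langle u,e\rangle|^\al\nu(de),\qquad b=\Lambda^{\al/2-1}.
\]
The geometric Brascamp--Lieb inequality [Ball (1991)] states that if unit vectors $e_i$ and weights $a_i>0$ satisfy $\sum a_ie_i\otimes e_i=I$, then
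$\int\prod g(\langle u,e_i\rangle)^{a_i}du\le(\int g)^n$ for $g\ge0$. With $g(x)=e^{-b|x|^\al}$ this proves the lemma for finitely supported $\nu$.

In general, partition the sphere into small cells. By Carath\'eodory's theorem, replace $\nu$ on each cell by a finitely supported measure with the same second moments. Then let the mesh tend to $0$ and apply Fatou's lemma.
\end{proof}

\begin{lemma}\label{mix}
Let $\Phi_y=2^{y\al H}\int_B|f_{2^{-y}t}|^\al dt$ and $J(y)=\int\min\{\Phi_0,\Phi_y\}\,d\m$. The covariance in {\rm(i$'$)} is at most $KJ(y)^{1/2}$ in absolute value.
\end{lemma}

\begin{proof}
Represent each component as a stable integral, and split it over $\{\Phi_0\ge\Phi_y\}$ and the complement. This gives $X=X'+X''$ with independent measurable summands. A stable variable $Y$ of scale $s$ satisfies $\E(1\wedge|Y|)\le\E|Y|^{\al/2}\le Ks^{\al/2}$. By the Cauchy--Schwarz inequality,
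\[
\E\varrho(X,X')+\E\varrho(S_yX,S_yX'')\le KJ(y)^{1/2}.
\]
The claim follows because $F(X')$ and $G(S_yX'')$ are independent.
\end{proof}

\subsection{General stable fields and moving averages}

For $\al\ge1$, the symmetries of the field already imply condition (ii).

\begin{theorem}\label{stable}
Let $1\le\al<2$. Suppose that $N=1$, or that the law of $X_0$ is invariant under rotations. Then {\rm(ii$'$)} holds, and
\begin{equation}\label{bounds}
K^{-1}p^{\beta H/N}\le M(p)\le Kp^{\beta(H/N+1/\al-1/2)}.
\end{equation}
If also $\beta<\al$ and {\rm(i)} holds, then the conclusions of Theorem \ref{main} hold. This applies in particular whenever $d=1$, $\al>1$ and $X_0$ has ergodic increments.

Suppose that $N=1$ and that $X_0$ is a mixed moving average, that is, $f_t(w,z)=G(w,t+z)-G(w,z)$ on a product $W\times\R$ with Lebesgue measure on the second factor. Then $M(p)\asymp p^{\beta H}$.
\end{theorem}

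\begin{proof}
By Lemmas \ref{easy}, \ref{upper} and \ref{lower}, it suffices to prove $(V_{\kappa_\al})$ in general and $(V_0)$ for mixed moving averages. We test against bump functions, as in proofs of Gaussian local nondeterminism, and obtain the required bounds by a Wiener-type argument.

For a finitely supported signed measure $u$ of total mass zero, let $\|u\|=\|\int f_t\,u(dt)\|_\al$. For $q\in\{\al,\infty\}$, let $[g]_q$ be the least constant such that
\[
\Big\|\Big(\int g(t-s)\,u(dt)\Big)_{s\in\Sigma}\Big\|_{\ell^q}\le[g]_q\|u\|
\]
for all $u$ and all finite $1$-separated sets $\Sigma$. This extended seminorm is invariant under translations and under $SO(N)$. It satisfies Minkowski's inequality for integrals and for pointwise convergent series. A $1/a$-separated set is a union of $K(1+a)^N$ sets that are $1$-separated. Hence
\begin{equation}\label{semi}
[g*h]_q\le\|h\|_1[g]_q,\qquad[g(\cdot/a)]_q\le Ka^{-H}(1+a)^N[g]_q.
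\end{equation}

Let $g(t)=\int f_th\,d\m$, where the real function $h\in(L^\al)^*$ is chosen so that $g\ne0$. Then $|g(t)-g(s)|\le K|t-s|^H$ and $[g]_\infty<\infty$. For a mixed moving average, choose $h$ supported in $W\times I$ for a unit interval $I$. H\"older's inequality gives
\[
\Big|\int g(t-s)\,u(dt)\Big|^\al\le K\int_{W\times(I-s)}\Big|\int f_t\,u(dt)\Big|^\al d\m,
\]
so $[g]_\al<\infty$ as well.

Fix a real $b\in C_c^\infty$ supported in the open unit ball, with $b(0)=1$ and $b=\Delta^Nb_0$ for some $b_0\in C_c^\infty$. Here $\Delta$ is the Laplacian. We claim that $[g]_q<\infty$ implies $[b]_q<\infty$.

Since $g$ is nonconstant and $H<1$, it is not a polynomial. Convolve it with a suitable real Schwartz function whose spectrum is compact and avoids $0$, and translate. This gives a bounded real function $g_1$ with such a spectrum, with $g_1(0)\ne0$ and $[g_1]_q<\infty$. Let $\rho$ be a smooth probability density supported in $(1,2)$, and put
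\[
g_2(t)=\int_{SO(N)}\int g_1(aOt)\rho(a)\,da\,dO.
\]
Then $g_2(0)\ne0$ and $[g_2]_q<\infty$. For $\xi\ne0$, the law of $aO\xi$ has a smooth density that depends smoothly on $\xi$. Applying the distribution $\widehat g_1$ to this density shows that $\widehat g_2\in C_c^\infty(\R^N\setminus\{0\})$.

The function $|\widehat g_2|$ is radial, because $g_2$ is radial if $N\ge2$ and real if $N=1$. So on any compact annulus, finitely many dilates of $\widehat g_2$ have no common zero. Every $\chi$ with $\widehat\chi\in C_c^\infty(\R^N\setminus\{0\})$ is therefore a finite sum of convolutions of dilates of $g_2$ with Schwartz functions. By \eqref{semi}, $[\chi]_q<\infty$.

A Littlewood--Paley decomposition gives $b=\sum_{i\in\mathbb Z}h_i(2^{-i}\cdot)$, where the $\widehat h_i$ are supported in one annulus and $\|h_i\|_1\le K2^{-3N|i|}$. Choose $\widehat\chi=1$ on that annulus, so that $h_i=h_i*\chi$. Summing with \eqref{semi} proves the claim.

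Now identify $u\in\R^n$ with $\sum u_j(\delta_{t_j}-\delta_0)$. Let $a_j$ be the integer power of $2$ with $a_j\le\ell_j<2a_j$, and put
\[
u_j'=\int b\big((t-t_j)/a_j\big)\,u(dt)=u_j+\sum_{i>j}u_i\,b\big((t_i-t_j)/a_j\big).
\]
The map $u\mapsto u'$ has determinant $1$. The points with $a_j=2^i$ are $2^i$-separated. By scaling,
\begin{equation}\label{bump}
\big\|(a_j^Hu_j')_{j:\,a_j=2^i}\big\|_{\ell^q}\le[b]_q\|u\|\qquad(i\in\mathbb Z).
\end{equation}

Take $q=\infty$. Then the $f_{t_j}$ are linearly independent. By the change of density theorem of Lewis (1978), their span has a representation as in Lemma \ref{BL} with $\mu$ a probability measure and $\Lambda=n$. In particular $\langle\Gamma u,u\rangle^{1/2}\ge\|u\|$. If $u_j=1$ and $u_i=0$ for $i>j$, then \eqref{bump} gives $\|u\|\ge\ell_j^H/K$. Gram--Schmidt orthogonalization gives $(\det\Gamma)^{1/2}\ge K^{-n}\prod\ell_j^H$. Lemma \ref{BL} now yields $(V_{\kappa_\al})$.

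For a mixed moving average take $q=\al$. Sum the $\al$-th powers of \eqref{bump} with the weights $\max\{2^i/a,a/2^i\}^{-\ep\al}$, whose sum is bounded uniformly in $a$. We obtain
$\sum_j|u_j'/\omega(\ell_j)|^\al\le K\|u\|^\al$. Integration in $u'$ gives $(V_0)$.
\end{proof}

Linear fractional stable motion has the kernel $f_t(z)=G(t+z)-G(z)$ on $\R$, where $G(z)=a_+z_+^{H-1/\al}+a_-z_-^{H-1/\al}$ and $(a_+,a_-)\ne(0,0)$. It is continuous when $1/\al<H<1$.

\begin{corollary}
For linear fractional stable motion with $1/\al<H<1$, the conclusions of Theorem \ref{main} hold for a constant multiple of $r^{1/H}\log\log(1/r)$ if $d\ge2$, and of $r^{1-H}(\log\log(1/r))^H$ if $d=1$.
\end{corollary}

\begin{proof}
Here $\beta\le1/H<\al$, so Lemma \ref{easy} gives (iii$'$). We have $\Phi_y(z)=2^y\Phi_0(2^yz)$ and $\Phi_0(z)\le K(1+|z|)^{-1-\al(1-H)}$. Splitting the integral at $|z|=2^{-y/2}$ gives $J(y)\le K(2^{-y/2}+2^{-y\al(1-H)/2})$. Apply Lemma \ref{mix} and Theorems \ref{stable} and \ref{explicit}.
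\end{proof}

\subsection{Harmonizable fractional stable fields}

Let $0<\al<2$ and
\[
X_0(t)=\mathrm{Re}\int_{\R^N}\frac{e^{i\langle t,x\rangle}-1}{|x|^{H+N/\al}}\,\widetilde Z_\al(dx),
\]
where $\widetilde Z_\al$ is a complex rotationally invariant stable random measure with Lebesgue control measure. This field is $H$-sssi and has a continuous version [Xiao (2010, Theorem 4.5)]. It attains the upper exponent in \eqref{bounds}.

\begin{theorem}
For the harmonizable fractional stable field with $0<\al<2$ and $N\ne Hd$,
\[
M(p)\asymp p^{\beta(H/N+1/\al-1/2)}.
\]
The conclusions of Theorem \ref{main} hold for a constant multiple of the first gauge in \eqref{harm} if $N<Hd$, and of the second if $N>Hd$. In the latter case there is a constant $K_2\in(0,\infty)$ such that
\[
\limsup_{r\to0}\frac{L(0,B(0,r))}{r^{N-Hd}\big(\log\log(1/r)\big)^{d(H/N+1/\al-1/2)}}=K_2\qquad\text{a.s.}
\]
\end{theorem}

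\begin{proof}
Up to a constant, a real kernel on $\R^N\times[0,2\pi]$ is
\[
f_t(x,\varphi)=\mathrm{Re}\big(e^{i\varphi}(e^{i\langle t,x\rangle}-1)\big)|x|^{-H-N/\al}.
\]
For $|t-s|\le h$ we have $|f_t-f_s|\le2(1\wedge h|x|)|x|^{-H-N/\al}$. The right side has $L^\al$ norm $Kh^H$, which proves \eqref{square} with $\kappa=\kappa_\al$. The same bound, with the integral split at $|x|=2^{y/2}$, gives $J(y)\le K(2^{-y\al H/2}+2^{-y\al(1-H)/2})$. Thus (i$'$) holds.

Realize each component by its LePage series [Xiao (2010, Lemma 4.4)], and let $\cG$ be generated by all the arrival times and frequencies. The remaining coefficients are independent rotationally invariant Gaussian variables. Given $\cG$, the field is therefore continuous and Gaussian with stationary increments. Fernique's theorem and the bound $\cN\le K(1+\sup_{[0,1]^N}|X|)^d$ give (iii$'$).

It remains to prove $(V_{\kappa_\al})$. Put $P_u(x)=\sum_ju_j(e^{i\langle t_j,x\rangle}-1)$. We apply Lemma \ref{BL} with
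\[
d\mu=|x|^{-N}dx\,d\varphi,\qquad\langle u,v\rangle=\mathrm{Re}(e^{i\varphi}P_u(x))|x|^{-H}.
\]
Then $\langle\Gamma u,u\rangle=\pi\int|P_u|^2|x|^{-2H-N}dx$. Up to a constant, $\Gamma$ is the covariance matrix of fractional Brownian motion at $t_1,\dots,t_n$. By Pitt (1978, Lemma 7.1), the conditional variance of that field at $t_j$, given its values at the earlier points, is at least $\ell_j^{2H}/K$. So $\det\Gamma\ge K^{-n}\prod\ell_j^{2H}$.

To bound $\Lambda$ we use a Nikolskii inequality for shift invariant spaces; compare Borwein and Erd\'elyi (2006). Let $\mathcal E$ be the complex span of $e^{i\langle t_j,\cdot\rangle}$, $0\le j\le n$, and let $(Q_j)$ be an orthonormal basis of $\mathcal E$ in $L^2(B(0,R))$. By averaging, some $x_0\in B(0,R)$ satisfies $\sum|Q_j(x_0)|^2\le KnR^{-N}$. Hence
\[
|P(x_0)|^2\le KnR^{-N}\int_{B(0,R)}|P|^2\qquad(P\in\mathcal E).
\]
Apply this to $P=P_u(\cdot+x-x_0)$ with $R=|x|/4$. We obtain
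\[
|P_u(x)|^2|x|^{-2H}\le Kn|x|^{-2H-N}\int_{B(x,|x|/2)}|P_u|^2\le Kn\langle\Gamma u,u\rangle.
\]
So we may take $\Lambda=Kn$, and Lemma \ref{BL} gives $(V_{\kappa_\al})$. Lemmas \ref{upper} and \ref{lower} give (ii$'$) and the order of $M(p)$. Theorem \ref{explicit} gives the remaining assertions.
\end{proof}

Since $\kappa_\al>0$, the Gaussian gauges \eqref{gauss} assign measure zero to the range of the harmonizable field when $N<Hd$, and to its zero set when $N>Hd$. For $N=1$ and $1/\al<H<1$, linear and harmonizable fractional stable motions have the same one-dimensional distributions after normalization. The difference between their gauges is therefore due to dependence alone.

\end{document}
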